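\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{\bf Remark}

\numberwithin{equation}{section}

\DeclareMathOperator{\Rop}{Rop}
\DeclareMathOperator{\Ord}{Ord}
\DeclareMathOperator{\br}{br}
\DeclareMathOperator{\Cr}{Cr}
\DeclareMathOperator{\lk}{lk}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ups}{\Upsilon}

\begin{document}

\title[Upsilon and ropelength]{The Upsilon invariant and the ropelength of algebraic knots and cables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Upsilon function of any knot differs from the parabola $-\tau t(1-t/2)$ by at most a constant times $t^{3/2}$ times the ropelength. The resulting lower bounds on ropelength hold throughout a concordance class. They determine the ropelength of every algebraic knot from its Puiseux characteristic, up to a factor of the order of the number of Puiseux pairs, and the order of the ropelength of all cables of a fixed knot.
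\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The ropelength $\Rop(K)$ of a knot $K$ is the least length of a rope of unit radius with which $K$ can be tied. This paper is concerned with its order of magnitude. For an upper bound one good configuration is enough. A lower bound has to exclude all better configurations, and few tools are available for that. We obtain one from knot Floer homology and apply it to algebraic knots and to cables, where the classical bounds can miss the truth by a power.

\subsection{Overview}
Two kinds of general lower bounds have been used. The first is the packing estimate
\begin{equation}\label{eq:buck}
	\Rop(K)\ge c\,\Cr(K)^{3/4}
\end{equation}
of Buck and Simon \cite{Buck,BS}, where $\Cr$ is the crossing number. Its exponent is attained by the $(p,p+1)$ torus knots \cite{CKS98}, see also \cite{DE}. The second kind is due to Diao \cite{Diao20,Diao22}. It is linear in the braid index or in the spread of the Kauffman polynomial modulo $2$, both of which are at most the arc index, and it gives $\Rop\ge c\Cr$ for alternating knots. In the other direction, \cite{DEPZ} gives an upper bound that is almost linear in $\Cr$. Constructions for torus knots and links, with attention to the constants, can be found in \cite{KT,Klotz1,Klotz2}.

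These results identify the order of the ropelength in families for which one of the two lower bounds is attained. They leave the problem open for algebraic knots, the links of irreducible plane curve singularities, in which bundles of strands of very different sizes are twisted by very different amounts.

We approach it through the concordance invariant $\Ups_K(t)$ of Ozsv\'ath, Stipsicz and Szab\'o \cite{OSS}. Our proofs rest on Chen's cabling inequality \cite{Chen} and on the bounds of Juh\'asz, Miller and Zemke \cite{JMZ} for the torsion order of knot Floer homology. Several other ideas below have precedents. Feller and Krcatovich \cite{FK} and Feller and Hubbard \cite{FHu} used the behavior of $\Ups$ near $t=2/n$ to detect twisting on $n$ strands. Gambaudo and Ghys \cite{GG} showed that the signature function of a long flow line is asymptotically a parabola whose coefficient is the helicity. The reduction of a link modulo $n$ in Section~\ref{sec:grid} corresponds, for $n=2$, to the use of nonorientable spanning surfaces in \cite{OSS2}. Cutting space recursively into boxes whose faces meet the knot rarely is familiar from Pardon's work on distortion \cite{Pardon}.

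\subsection{Main results}
Let $\tau$ be the concordance invariant of \cite{OS}. The central result is Theorem~\ref{thm:main}, which states that
$$
	\Big|\Ups_K(t)+\tau(K)\,t\Big(1-\frac t2\Big)\Big|\le C\,t^{3/2}\Rop(K),\qquad 0\le t\le 2,
$$
for every knot $K$. The left-hand side depends only on the concordance class of $K$. A first consequence is the inequality
$$
	|\tau(K)|\le C\sqrt{\br(K)}\,\Rop(K)
$$
of Corollary~\ref{cor:bridge}, where $\br$ is the bridge index.

In Theorem~\ref{thm:algebraic} we turn to an algebraic knot $K$ with Puiseux characteristic $(\beta_0;\beta_1,\dots,\beta_g)$. With $e_k=\gcd(\beta_0,\dots,\beta_k)$, we show that
$$
	c\max_{1\le k\le g}\beta_k\sqrt{e_{k-1}}\le\Rop(K)\le C\sum_{k=1}^g\beta_k\sqrt{e_{k-1}},
$$
and that the lower bound holds for every knot concordant to $K$. This settles the order of the ropelength when the number $g$ of Puiseux pairs is bounded. For unbounded $g$ the sum can exceed the maximum by a factor of up to $g\le\log_2\beta_0$, and we do not close this gap. In Theorem~\ref{thm:cable} we show that the $(p,q)$-cable of a fixed nontrivial knot has ropelength of order $\sqrt p\,(p+|q|)$, uniformly in $p$ and $q$.

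The proof of Theorem~\ref{thm:main} looks at a thick knot at the scale $r\approx t^{-1/2}$. What happens inside a cube of side $r$ contributes to $\Ups$ a function that is exactly linear on $[0,t]$. Once these contributions are removed, only the net flux of the knot through the faces of the cubes is left. Band moves then collect this flux into bundles of $2/t$ parallel strands. Because $\Ups(2)=0$, the knotting of such a bundle is invisible and only its framing counts. The framing produces the parabola.

\subsubsection*{\bf{Notation:}}
The letters $c,C$ denote positive universal constants that may change from line to line, and $X=O(Y)$ means $|X|\le CY$. A subscript indicates a dependence, as in $C_J$. We write $L\sqcup L'$ for a split union and $K_{p,q}$ for the cable of $K$ that runs $p$ times along the Seifert longitude and $q$ times along the meridian. In the braid group, $\delta_n=\sigma_1\cdots\sigma_{n-1}$ acts on the first $n$ strands.

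\section{Band moves and knot Floer invariants}\label{sec:prelim}

\subsubsection*{\bf{Convention:}}
Knots and links are tame and oriented, and a link may be empty. A band move is an oriented band surgery. The edges of a polygonal link are called sticks. A box is a product of three compact intervals.

\subsection{Ropelength and lattice knots}
The thickness of a closed $C^{1,1}$ curve is the radius of its largest embedded open normal tube, and $\Rop(K)$ is the infimum of length divided by thickness over curves of type $K$, see \cite{LSDR,CKS02}. A lattice knot is a simple closed path along the edges of $\Z^3$. Every $K$ is represented by a lattice knot of length
\begin{equation}\label{eq:lattice}
	\ell\le 14\Rop(K),
\end{equation}
see \cite[Lemma~1]{DEJ} and \cite[Section~3]{Diao22}.

\subsection{Upsilon and the torsion order}
We use the following facts.
\begin{enumerate}
	\item[(A)] (\cite{OSS}) The function $\Ups_K:[0,2]\to\R$ is continuous and piecewise linear. It is a smooth concordance invariant and is additive under connected sum. It satisfies $\Ups_K(0)=\Ups_K(2)=0$, and its slope at $0$ is $-\tau(K)$. If $K$ and $K'$ are related by $b$ band moves, then $|\Ups_K(t)-\Ups_{K'}(t)|\le bt/2$.

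	\item[(B)] (\cite{JMZ}) Let $\Ord(K)$ be the least $k\ge0$ such that $v^k$ annihilates the torsion of the $\F_2[v]$-module $HFK^-(K)$. Then
	$$
		\Ord(K)\le\br(K)-1,\qquad \Ord(K\#K')=\max\{\Ord(K),\Ord(K')\}.
	$$
	If $K$ and $K'$ are related by $b$ band moves, then $|\Ord(K)-\Ord(K')|\le b$.

	\item[(C)] (\cite{Chen}) For coprime $p\ge1$ and $q$, and for $0\le t\le2/p$,
	$$
		\Big|\Ups_{K_{p,q}}(t)-\Ups_K(pt)+\frac{(p-1)q}{2}\,t\Big|\le\frac{p-1}{2}\,t.
	$$
\end{enumerate}
The next lemma may well be known to experts. A proof is in the Appendix.

\begin{lemma}\label{lem:linear}
	We have $\Ups_K(t)=-\tau(K)t$ for $0\le t\le 2/(\Ord(K)+1)$.
\end{lemma}

For $0<t\le2$ we call a knot \emph{$t$-small} if $\Ord(K)+1\le2/t$, and we set
$$
	\omega_t(K):=\frac{8}{t^2}\big(\Ups_K(t)-2\Ups_K(t/2)\big).
$$
This expression ignores linear terms and takes the value $h$ on the function $ht^2/4$. By Lemma~\ref{lem:linear} it vanishes on $t$-small knots. A $2$-small knot has $\Ups\equiv0$, since $\Ups(2)=0$.

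\subsection{A distance on links}
Let $d_t(L,L')$ be the least number of steps needed to pass from $L$ to $L'$, up to isotopy, where a step is a band move or the addition or deletion of a split $t$-small knot. This is a finite metric on link types, and $d_t\le d_2$.

\begin{lemma}\label{lem:lip}
	For knots $K,K'$ and $0<t\le2$,
	$$
		|\omega_t(K)-\omega_t(K')|\le\frac8t\,d_t(K,K'),\qquad |\Ups_K(t)-\Ups_{K'}(t)|\le d_2(K,K').
	$$
\end{lemma}
\begin{proof}
	A split knot can be kept in a small ball that the other steps avoid. We may therefore make all additions first and all deletions last. Joining a split knot to $K$ or to $K'$ takes one band move. Hence $K\#J$ and $K'\#J'$ are related by $d_t(K,K')$ band moves, where $J$ and $J'$ are connected sums of $t$-small knots. The first inequality now follows from (A). The second follows in the same way, with $2$-small knots.
\end{proof}

We extend $\omega_t$ to all links by
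$$
	\omega_t(L):=\inf_K\Big\{\omega_t(K)+\frac8t\,d_t(K,L)\Big\},
$$
where $K$ runs over knots. The values on knots do not change, and
\begin{equation}\label{eq:lip}
	|\omega_t(L)-\omega_t(L')|\le\frac8t\,d_t(L,L')
\end{equation}
for all links. In particular $|\omega_t(\emptyset)|\le8/t$.

\subsection{Cutting along boxes}\label{sec:cut}
A polygonal link is \emph{transverse} to a box $Q$ if it misses the edges of $Q$ and has no vertex on $\partial Q$. The following lemma is proved in the Appendix.

\begin{lemma}\label{lem:sticks}
	\begin{enumerate}
		\item[(i)] Let $L$ be transverse to $Q$ and meet $\partial Q$ in $m$ points. Then the entry points can be joined to the exit points by $m/2$ disjoint polygonal arcs in $\partial Q$, with $O(m)$ sticks in total.
		\item[(ii)] A nonempty polygonal link with $s$ sticks can be turned into a knot with $O(s)$ sticks by fewer than $s$ band moves.
	\end{enumerate}
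\end{lemma}

Band moves along the arcs in (i) turn $L$ into a split union $L_Q\sqcup L^Q$. Here $L_Q$ is the part of $L$ inside $Q$ and $L^Q$ is the part outside, each closed up by a copy of the arcs. We call this \emph{cutting along $Q$}.

\begin{proposition}\label{prop:glue}
	Let $Q_1,\dots,Q_k$ be boxes, any two of which are disjoint or meet in a common face, edge or vertex. Let $L,L'$ be polygonal links transverse to all of them. Assume that $L$ and $L'$ coincide outside $\bigcup_iQ_i$ and near each face that belongs to only one box, and that they have the same algebraic intersection number with every other face. Let $s_i$ be the total number of sticks of $L$ and $L'$ that meet $Q_i$. Then
	$$
		d_2(L,L')\le C\sum_is_i^2,\qquad\text{and}\qquad d_t(L,L')\le C\sum_is_i\quad\text{if }\max_is_i\le c/t.
	$$
\end{proposition}
\begin{proof}
	We first estimate the cost of deleting a split polygonal link with $s$ sticks. It has a diagram with at most $s^2$ crossings, and a crossing change takes two band moves. So it can be made an unlink and deleted in $O(s^2)$ steps of $d_2$. On the other hand, a knot with $O(s)$ sticks has bridge index $O(s)$, so by (B) it is $t$-small when $s\le c/t$. In that case Lemma~\ref{lem:sticks}(ii) deletes the link in $O(s)$ steps of $d_t$.

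	If $k=1$, we cut $L$ and $L'$ along $Q=Q_1$ using the same arcs. Then $L^Q=(L')^Q$, while $L_Q$ and $L'_Q$ have $O(s_1)$ sticks and can be deleted. This proves the claim for one box.

	In general, consider a face shared by $Q_i$ and $Q_j$. Shrink it slightly and thicken it to a thin box that both links cross in straight segments. We can take these thin boxes pairwise disjoint. In each of them we keep $L$ near the boundary, insert the segments of $L'$ in a middle layer, and discard the rest of $L$. In each of the two remaining layers there are as many incoming as outgoing loose ends, because the algebraic intersection numbers agree. We join them in pairs by paths of two sticks in general position. This is a change inside one box that involves $O(\min\{s_i,s_j\})$ sticks.

	After all these changes the link coincides with $L'$ near every $\partial Q_i$ and has $O(s_i)$ sticks meeting $Q_i$. We apply the case of one box to each thin box and then to each $Q_i$.
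\end{proof}

\section{Grid cycles}\label{sec:grid}
In this section we estimate $\omega_t$ on a class of model links, which are determined by their flux through a coarse grid.

\subsection{The link of a grid cycle}
A \emph{passage} is an oriented horizontal segment $e\times\{h\}$, where $e$ is an edge of the square lattice $\Z^2$ and $h\in\R$. A \emph{grid cycle} $z$ is a compactly supported integral $1$-cycle made of finitely many passages, at distinct heights and with positive weights, and of segments of the vertical lines $\{v\}\times\R$, $v\in\Z^2$.

Let $\varphi_v(h)$ be the upward multiplicity of $z$ over $v$ at height $h$. It jumps only at the passages that start or end over $v$, and by their weights, so the passages determine $z$. We set
$$
	|z|:=\text{total weight of the passages},\qquad w(z):=\max_{v,h}|\varphi_v(h)|.
$$
Every passage has weight at most $2w(z)$. We call $z$ \emph{balanced} if, over each edge $e$, the weights of the passages add up to zero when counted with sign.

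To define the link $L(z)$, first split each passage of weight $m$ into $m$ passages of weight one at very close heights. For $v\in\Z^2$ and $j\ge1$ let $v_j=v+\frac1{10j}(1,1)$. Draw vertical sticks along
$$
	\{v_j\}\times\{h:|\varphi_v(h)|\ge j\},
$$
oriented by the sign of $\varphi_v$. At the height of a passage from $v$ to $v'$, the function $|\varphi_v|$ jumps between $j-1$ and $j$ for some $j$, and $|\varphi_{v'}|$ jumps between $j'-1$ and $j'$. At this height draw the horizontal path $v_j\to v\to v'\to v'_{j'}$. The other vertical sticks present near $v$ and $v'$ lie farther out on the diagonals, so the result is an embedded link.

The number of sticks of $L(z)$ that meet $(v+[-\frac12,\frac12]^2)\times[h,h']$ is at most
\begin{equation}\label{eq:count}
	|\varphi_v(h)|+C\cdot\big(\text{weight of the passages at $v$ with height in $[h,h']$}\big).
\end{equation}
Finally, with $u=(\frac12,\frac12,0)$ the cycles $z$ and $z+u$ are disjoint, and we define the \emph{helicity}
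$$
	H(z):=\lk(z,z+u).
$$

\subsection{Parallel copies}

\begin{lemma}\label{lem:parallel}
	For each grid cycle $y\ne0$ there are a knot $Y$ and an integer $f$ with
	$$
		|f-H(y)|\le Cw(y)|y|
	$$
	such that, for every $n\ge1$, the link $L(ny)$ is related to $Y_{n,nf+1}$ by at most $n|y|$ band moves. Consequently
	\begin{equation}\label{eq:scale}
		\big|\omega_t(L(ny))-n^2\omega_{nt}(L(y))\big|\le\frac{Cn|y|}{t},\qquad 0<t\le\frac2n.
	\end{equation}
\end{lemma}
\begin{proof}
	We may assume that all weights of $y$ are one. The link $L(y)$ consists of segments in the walls $e\times\R$ and of disjoint arcs in the diagonal half-planes attached to the lines $\{v\}\times\R$. Thickening each piece inside its wall or half-plane gives an embedded ribbon. Each arc in a half-plane reverses the vertical order across the ribbon, and each component contains an even number of such arcs because $\Z^2$ is bipartite. The ribbon is therefore a union of annuli.

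	If two passages of $y$ are joined by an arc in a half-plane, then in $L(ny)$ the $i$-th lowest copy of one is joined to the $i$-th highest copy of the other. After an isotopy in the half-planes, $L(ny)$ thus consists of $n$ parallel copies of $L(y)$ on the ribbon. Let $L'$ be a nearby parallel copy and put $f=\lk(L(y),L')$.

	Translate $L'$ horizontally to $L'+u$ along a generic path of two short segments. It crosses $L(y)$ only when a horizontal stick of one link meets a vertical stick of the other. Each horizontal stick has $O(w(y))$ vertical sticks within reach at its height, so there are $O(w(y)|y|)$ crossings. At the end the linking number is $H(y)$. This proves the estimate for $f$.

	The link $L(y)$ has $\mu\le|y|$ components. Connect the annuli by $\mu-1$ bands and perform the corresponding band moves inside the resulting oriented surface. This turns $L(y)$ into a knot $Y$. Its surface framing is $f$, since it represents the same homology class on the surface. With $n(\mu-1)$ band moves $L(ny)$ becomes $n$ parallel copies of $Y$, and $n-1$ further moves insert $\delta_n$ and give $Y_{n,nf+1}$.

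	By (C), $\omega_t(Y_{n,nf+1})=n^2\omega_{nt}(Y)+O(n/t)$. We obtain \eqref{eq:scale} by applying \eqref{eq:lip} to $L(ny)$ at $t$ and to $L(y)$ at $nt$.
\end{proof}

\subsection{Reduction modulo $n$}

\begin{proposition}\label{prop:reduce}
	There are universal constants $c_0,C_0>0$ with the following property. Let $n\ge1$ be an integer and $z$ a balanced grid cycle with $w(z)\le n$. Then there is a balanced grid cycle $y$ such that
	$$
		n|y|\le C|z|,\qquad w(y)\le C_0,\qquad |H(z)-n^2H(y)|\le Cn|z|,
	$$
	and
	$$
		d_2\big(L(z),L(ny)\big)\le Cn|z|,\qquad d_t\big(L(z),L(ny)\big)\le C|z|\quad\text{if }n\le c_0/t.
	$$
\end{proposition}
\begin{proof}
	Partition the edges of $\Z^2$ into four classes, such that edges of the same class have no common vertex. In four rounds, one for each class, we make all weights divisible by $n$. At the start of each round the current cycle $x$ will be balanced, with $w(x)\le Cn$ and $|x|\le C|z|$.

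	\medskip
	\noindent\textit{Rounding over one edge:}
	Let $e$ be an edge of the current class, oriented from $v$ to $v'$. Let $\lambda_e$ be the weight of all passages with an endpoint over $v$ or $v'$. Then $\sum_e\lambda_e\le2|x|$, and we only consider edges with $\lambda_e>0$. Choose heights $h_0<\dots<h_k$, different from those of all passages, such that these passages lie between $h_0$ and $h_k$, each interval $[h_{i-1},h_i]$ carries weight at most $Cn$ of them, and each interval but the last carries at least $n$. Thus $k-1\le\lambda_e/n$.

	Let $S_e(h)$ be the signed weight of the passages over $e$ below $h$. As $x$ is balanced, $S_e(h_0)=S_e(h_k)=0$. Replace the passages over $e$ in the $i$-th interval by a single one, at a height in that interval not used before, with signed weight
	$$
		n\lfloor S_e(h_i)/n\rfloor-n\lfloor S_e(h_{i-1})/n\rfloor,
	$$
	omitting it if this is zero. The new cycle $x'$ is balanced, and its function $S'_e$ satisfies $|S_e-S'_e|\le Cn$. Only $\varphi_v$ and $\varphi_{v'}$ change, by opposite amounts $\pm(S_e-S'_e)$. If $k=1$ there is no new passage, and otherwise the new weight is at most $Cnk\le C\lambda_e$.

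	Edges of the same class do not affect each other. So the bounds on $w(x)$ and $|x|$ persist after the round, with larger constants. After four rounds we reach a cycle $ny$ with $n|y|\le C|z|$ and $w(y)\le C_0$.

	\medskip
	\noindent\textit{The cost:}
	Let $R_e$ be the rectangle $e+[-\frac14,\frac14]^2$ and $Q_i=R_e\times[h_{i-1},h_i]$. The links $L(x)$ and $L(x')$ coincide outside these boxes and near the boundary of their union. They have the same algebraic intersection number $\varphi_v+\varphi_{v'}$ with each horizontal face. By \eqref{eq:count}, the number $s_i$ of their sticks that meet $Q_i$ is at most $C\min\{n,\lambda_e\}$. Hence $\sum_is_i\le C\lambda_e$, whether $k=1$ or $k\ge2$. Proposition~\ref{prop:glue} gives the cost $Cn\lambda_e$ for $d_2$, and $C\lambda_e$ for $d_t$ when $n\le c_0/t$. We sum over the edges and the rounds.

	\medskip
	\noindent\textit{The helicity:}
	We have $z-ny=\partial\Sigma$, where $\Sigma$ is the $2$-chain with coefficient $\pm(S_e-S'_e)=O(n)$ on each wall $e\times\R$. By bilinearity,
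	$$
		H(z)-n^2H(y)=\lk(\partial\Sigma,z+u)+\lk(ny-u,\partial\Sigma).
	$$
	These are intersection numbers with $\Sigma$. A passage translated by $\pm u$ crosses exactly one wall, and a translated vertical line meets none. The right-hand side is therefore $O(n|z|+n^2|y|)=O(n|z|)$.
\end{proof}

\subsection{Upsilon and helicity}
Fix once and for all an integer $M\ge\max\{1,C_0,2/c_0\}$.

\begin{proposition}\label{prop:helicity}
	Let $z$ be a balanced grid cycle, and let $t\in(0,2]$ be rational with $t\,w(z)\le2/M$. Then
	$$
		|\omega_t(L(z))-H(z)|\le\frac{C(|z|+1)}{t}.
	$$
\end{proposition}
\begin{proof}
	The case $z=0$ is clear, so let $z\ne0$.

	\medskip
	\noindent\textit{The value $t=2/M$:}
	Let $y\neq0$ be balanced with $w(y)\le M$, and let $Y$ be its knot from Lemma~\ref{lem:parallel}. We claim that
	\begin{equation}\label{eq:fixed}
		\Ups_Y(2/m)=-\frac{m-1}{m^2}H(y)+O(|y|),\qquad m\in\{M,2M\}.
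	\end{equation}
	Proposition~\ref{prop:reduce} with $n=m$ gives $y'$ with $|y'|\le C|y|$ and $w(y')\le C_0$ such that
	$$
		d_2(Y,L(my'))\le C|y|,\qquad H(y)=m^2H(y')+O(|y|).
	$$
	If $y'=0$, both sides of \eqref{eq:fixed} are $O(|y|)$ by Lemma~\ref{lem:lip}. Otherwise let $Y'$ and $f'$ be associated with $y'$. Lemmas~\ref{lem:lip} and~\ref{lem:parallel}, together with (C), give
	\begin{align*}
		\Ups_Y(2/m)&=\Ups_{Y'_{m,mf'+1}}(2/m)+O(|y|)\\
		&=\Ups_{Y'}(2)-(m-1)f'+O(|y|).
	\end{align*}
	Since $\Ups_{Y'}(2)=0$ and $f'=H(y')+O(|y|)$, this proves \eqref{eq:fixed}.

	Now insert \eqref{eq:fixed} in the definition of $\omega_{2/M}(Y)$. The coefficient of $H(y)$ is
	$$
		2M^2\Big(-\frac{M-1}{M^2}+2\,\frac{2M-1}{4M^2}\Big)=1.
	$$
	With \eqref{eq:lip} we conclude that
	\begin{equation}\label{eq:fixed2}
		\omega_{2/M}(L(y))=H(y)+O(|y|).
	\end{equation}

	\medskip
	\noindent\textit{General $t$:}
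	Write $t=2b/(Mn)$ with positive integers $b,n$, and put $s=t/b=2/(Mn)$. Then $w(bz)\le n\le c_0/s$. Apply Proposition~\ref{prop:reduce} to $bz$ and $n$, and let $y$ be the resulting cycle. If $y\ne0$, consecutive terms of the list
	\begin{gather*}
		b^2\omega_t(L(z)),\quad \omega_s(L(bz)),\quad \omega_s(L(ny)),\\
		n^2\omega_{2/M}(L(y)),\quad n^2H(y),\quad b^2H(z)
	\end{gather*}
	differ by $O(b|z|/s)$. This follows, in order, from \eqref{eq:scale}, from \eqref{eq:lip} and the bound for $d_s$, from \eqref{eq:scale}, from \eqref{eq:fixed2}, and from the bound for the helicity. Throughout we use $n|y|\le Cb|z|$ and $n\le 2/s$. If $y=0$ we skip the fourth term, since then $|\omega_s(L(ny))|\le8/s$ and $H(y)=0$. Division by $b^2$ finishes the proof.
\end{proof}

\section{The Upsilon function of a thick knot}

\subsection{The main inequality}

\begin{theorem}\label{thm:main}
	There is a universal constant $C$ such that, for every knot $K$ and every $t\in[0,2]$,
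	\begin{equation}\label{eq:main}
		\Big|\Ups_K(t)+\tau(K)\,t\Big(1-\frac t2\Big)\Big|\le C\,t^{3/2}\Rop(K).
	\end{equation}
\end{theorem}

\begin{corollary}\label{cor:bridge}
	Every knot satisfies
	$$
		|\tau(K)|\le C\sqrt{\Ord(K)+1}\,\Rop(K)\le C\sqrt{\br(K)}\,\Rop(K).
	$$
\end{corollary}
\begin{proof}
	At $t=2/(\Ord(K)+1)$ the left-hand side of \eqref{eq:main} equals $|\tau(K)|t^2/2$, by Lemma~\ref{lem:linear}. The second inequality is (B).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
By \eqref{eq:lattice} it suffices to treat a lattice knot $K$ of length $\ell$, with $\ell$ in place of $\Rop(K)$.

\subsubsection{Inside a cube}
Consider a cube $Q$ that meets $K$, whose side $r$ is a power of two and whose vertices lie in $(\Z+\frac12)^3$. The knot crosses $\partial Q$ orthogonally in $m_Q\le6r^2$ points. Cut it along a slightly shrunken copy of $Q$, as in Section~\ref{sec:cut}. The inner link $K_Q$ has at most $\max\{1,m_Q/2\}$ components. Let $J_Q$ be any knot obtained from it by band moves that join distinct components.

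\begin{lemma}\label{lem:cube}
	We have $\Ord(J_Q)\le Cr^2$.
\end{lemma}
\begin{proof}
	Let $o(r)$ be the supremum of $\Ord(J_Q)$ over all such cubes of side $r$ and all choices. A cube of side one contains a single lattice point, so $K_Q$ is then a knot with $O(1)$ sticks and $o(1)\le C$.

	For $r\ge2$, divide $Q$ into eight cubes $Q_i$ of side $r/2$. Cut $K_Q$ along shrunken copies of those that meet $K$, chosen to miss the arcs that close up $K_Q$. After $O(r^2)$ band moves we have the split union of the links $K_{Q_i}$ and a remainder. The remainder consists of closing arcs and of short segments across the faces, so it has $O(r^2)$ sticks.

	By Lemma~\ref{lem:sticks}(ii), another $O(r^2)$ band moves produce the connected sum of the knots $J_{Q_i}$ and a knot with $O(r^2)$ sticks. Now (B) gives
	$$
		o(r)\le\max\{o(r/2),Cr^2\}+Cr^2,
	$$
	and the lemma follows by summing a geometric series.
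\end{proof}

\subsubsection{Passing to a grid cycle}

\begin{proposition}\label{prop:coarse}
	For each power of two $r\ge1$ there is a balanced grid cycle $z$ with $|z|\le C\ell/r$ and $w(z)\le Cr^2$ such that
	$$
		d_t(K,L(z))\le C\Big(\frac\ell r+1\Big)\qquad\text{for all }0<t\le c/r^2.
	$$
\end{proposition}
\begin{proof}
	Consider the $r^3$ cubical grids of side $r$ with vertices in $(\Z+\frac12)^3$. A given edge of $K$ crosses a face in a fraction $1/r$ of them. We fix a grid whose faces meet $K$ in at most $\ell/r$ points.

	Cut $K$ along a shrunken copy of each cube $Q$ that it meets, and turn $K_Q$ into $J_Q$. By Lemma~\ref{lem:cube} the knot $J_Q$ is $t$-small, and we delete it. All this takes $O(\ell/r+1)$ steps. The remaining link $K_0$ crosses the faces exactly as $K$ does, and has $O(m_Q)$ sticks meeting each $Q$.

	Translate and rescale, so that the cubes become the unit cubes centered at the points of $\Z^3$. For each crossing of $K_0$ with a vertical face, put a passage of weight one through that face, with the same direction and at a generic height. As $K_0$ is closed, these passages define a grid cycle $z_0$, and $L(z_0)$ has the same algebraic intersection number as $K_0$ with every face, horizontal or vertical. In particular $|z_0|\le\ell/r$ and $w(z_0)\le Cr^2$. By \eqref{eq:count}, $L(z_0)$ has $O(m_Q)$ sticks meeting $Q$. Proposition~\ref{prop:glue} gives $d_t(K_0,L(z_0))\le C\ell/r$.

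	It remains to balance $z_0$. Its projection to the plane is a $1$-cycle of $\Z^2$, whose negative is a sum of simple closed lattice paths of total length at most $|z_0|$. Lift each of these paths to its own range of heights above $z_0$, with its passages at increasing heights in the order of the path. Let $z$ be the sum of $z_0$ and these lifts. Then $z$ is balanced, and $L(z)$ is the split union of $L(z_0)$ and at most $|z_0|$ unknots.
\end{proof}

\subsubsection{Small values of $t$}
Let $t_0\in(0,1)$ be a sufficiently small universal constant. Given $0<t\le t_0$, choose a power of two $r$ with $t_0/(4t)<r^2\le t_0/t$, and take $z$ from Proposition~\ref{prop:coarse}. For rational $t'\in[t/2,t]$, Proposition~\ref{prop:helicity} and \eqref{eq:lip} give
$$
	|\omega_{t'}(K)-H(z)|\le C(\ell t^{-1/2}+t^{-1}).
$$
By continuity this holds for all $t'\in[t/2,t]$. We deduce that
\begin{equation}\label{eq:step}
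	|\omega_t(K)-\omega_{t'}(K)|\le C\ell t^{-1/2},\qquad t/2\le t'\le t\le t_0.
\end{equation}
Indeed, if $t>2/\ell$ the term $t^{-1}$ is absorbed in the other one. If $t\le2/\ell$, then $K$ is $t$-small because $\br(K)\le\ell$, and the left-hand side is zero.

Put $h=\omega_{t_0}(K)$. Summing \eqref{eq:step} over dyadic scales gives $\omega_t(K)=h+O(\ell t^{-1/2})$ for $t\le t_0$. By the definition of $\omega_t$,
$$
	\frac{\Ups_K(t)}{t}-\frac{\Ups_K(t/2)}{t/2}=\frac t8\,\omega_t(K).
$$
We add these identities for $t,t/2,t/4,\dots$ and use that the slope of $\Ups_K$ at $0$ is $-\tau(K)$. The result is
\begin{equation}\label{eq:small}
	\Ups_K(t)=-\tau(K)t+\frac h4t^2+O(\ell t^{3/2}),\qquad 0\le t\le t_0.
\end{equation}

\subsubsection{Identifying the parabola}
Fix the integer $n=\lceil2/t_0\rceil$. Dilate $K$ by the factor $n$ and take its translates by $j(1,1,1)$ for $0\le j\le n-1$. They are parallel curves on an embedded annulus, because the edges of the lattice $n\Z^3$ are disjoint from their translates by $s(1,1,1)$ for $0<s<n$. After a further dilation by a constant, we can insert $\delta_n$ on the lattice near one edge. We obtain a cable $K'=K_{n,nf+1}$, for some $f$, as a lattice knot of length $O(\ell)$.

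For $0\le t\le2$ we apply \eqref{eq:small} to $K'$ at the point $t/n\le t_0$. With (C) this gives
$$
	\Ups_K(t)=at+bt^2+O(\ell t^{3/2}+t),\qquad 0\le t\le2,
$$
for some numbers $a,b$. Letting $t\to0$ shows that $a=-\tau(K)+O(1)$. Since $\Ups_K(2)=0$, we get $b=\tau(K)/2+O(\ell)$. This proves \eqref{eq:main} for $t_0\le t\le2$. Comparison with \eqref{eq:small} at $t=t_0$ shows that $h=2\tau(K)+O(\ell)$, and then \eqref{eq:small} gives \eqref{eq:main} for $t\le t_0$.\qed

\section{Algebraic knots and cables}

\subsection{The order of the ropelength}
We recall the description of algebraic knots from \cite{EN,Wall}. A Puiseux characteristic is a sequence of positive integers $\beta_0<\beta_1<\dots<\beta_g$, with $g\geq1$, such that the numbers $e_k=\gcd(\beta_0,\dots,\beta_k)$ decrease strictly to $e_g=1$. Its knot $K$ is the link of the branch $s\mapsto(s^{\beta_0},s^{\beta_1}+\dots+s^{\beta_g})$.

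Let $K^{(0)}$ be the unknot, and let $K^{(k)}$ be the knot with characteristic $(\beta_0/e_k;\beta_1/e_k,\dots,\beta_k/e_k)$, so that $K^{(g)}=K$. Then $K^{(k)}$ is the $(p_k,q_k)$-cable of $K^{(k-1)}$, where
\begin{equation}\label{eq:cabling}
	p_k=\frac{e_{k-1}}{e_k},\qquad q_1=\frac{\beta_1}{e_1},\qquad q_{k+1}=p_{k+1}p_kq_k+\frac{\beta_{k+1}-\beta_k}{e_{k+1}}.
\end{equation}
Since $K$ is a closed positive braid, $\tau(K)$ is its genus \cite{Liv}. Thus $2\tau(K)$ is the Milnor number,
\begin{equation}\label{eq:milnor}
	2\tau(K)=\sum_{j=1}^g(e_{j-1}-e_j)(\beta_j-1).
\end{equation}

\begin{theorem}\label{thm:algebraic}
	Let $K$ be the algebraic knot with Puiseux characteristic $(\beta_0;\beta_1,\dots,\beta_g)$, and let $K'$ be any knot smoothly concordant to $K$. Then
	$$
		\Rop(K')\ge c\max_{1\le k\le g}\beta_k\sqrt{e_{k-1}},\qquad \Rop(K)\le C\sum_{k=1}^g\beta_k\sqrt{e_{k-1}}.
	$$
\end{theorem}

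\begin{theorem}\label{thm:cable}
	Let $J$ be a nontrivial knot. For all coprime integers $p\ge2$ and $q$,
	$$
		c_J\sqrt p\,(p+|q|)\le\Rop(J_{p,q})\le C_J\sqrt p\,(p+|q|).
	$$
\end{theorem}

\begin{rem}
	The knot with characteristic $(n^4;n^4+n^2,n^7+1)$ has ropelength of order $n^8$. From the braid \eqref{eq:braid} below, its crossing number is $O(n^9)$ and its arc index is $O(n^7)$. So the two classical lower bounds give at most the order $n^7$.
\end{rem}

\begin{rem}
	For $g=1$ we have $2\tau=(\beta_0-1)(\beta_1-1)$ and $\br\le\beta_0$. The upper bound in Theorem~\ref{thm:algebraic} then shows that Corollary~\ref{cor:bridge}, and \eqref{eq:main} at $t=2/\beta_0$, are equalities up to constants. The exponents $1/2$ and $3/2$ are therefore optimal.
\end{rem}

\subsection{Proofs of Theorems~\ref{thm:algebraic}~\&~\ref{thm:cable}}

\subsubsection{Lower bounds}
Put $G_K(t)=\Ups_K(t)+\tau(K)t$, so that $G_K(2)=2\tau(K)$. At $t=2/n$, Theorem~\ref{thm:main} says that
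\begin{equation}\label{eq:test}
	\Big|G_K\Big(\frac2n\Big)-\frac{2\tau(K)}{n^2}\Big|\le Cn^{-3/2}\Rop(K')
\end{equation}
whenever $K'$ is concordant to $K$. Fact (C) and its limit as $t\to0$ give
\begin{equation}\label{eq:Gcable}
	\begin{gathered}
	|G_{J_{p,q}}(t)-G_J(pt)|\le(p-1)t,\qquad 0\le t\le2/p,\\
	2\tau(J_{p,q})=2p\tau(J)+(p-1)q+O(p).
	\end{gathered}
\end{equation}

\medskip
\noindent\textit{Algebraic knots:}
Fix $k$, and put $e=e_{k-1}$ and $t=2/e$. For $k\le j\le g$ we apply \eqref{eq:Gcable} to $K^{(j)}$ at the point $e_jt\le2/p_j$. The errors add up to $\sum_{j\ge k}(e_{j-1}-e_j)t\le2$, so
$$
	|G_K(2/e)-2\tau(K^{(k-1)})|\le2.
$$
By \eqref{eq:milnor}, and since $e_k\le e/2$,
\begin{align*}
	2\tau(K)-2e^2\tau(K^{(k-1)})&=\sum_{j<k}(e_{j-1}-e_j)(e-1)+\sum_{j\ge k}(e_{j-1}-e_j)(\beta_j-1)\\
	&\ge\frac{e\beta_k}{4}.
\end{align*}
Hence \eqref{eq:test} yields $\beta_k/(4e)-2\le Ce^{-3/2}\Rop(K')$. If $\beta_k\ge16e$, this gives $\Rop(K')\ge c\beta_k\sqrt e$.

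Otherwise $\beta_k\sqrt e\le16\beta_0^{3/2}$. Since $\br(K)\le\beta_0$, Lemma~\ref{lem:linear} gives $G_K(2/\beta_0)=0$. By \eqref{eq:milnor} we have $2\tau(K)\ge\beta_0^2/2$. So \eqref{eq:test} with $n=\beta_0$ shows that $\Rop(K')\ge c\beta_0^{3/2}$, which covers this case too.

\medskip
\noindent\textit{Cables:}
Using \eqref{eq:Gcable} in \eqref{eq:test} with $n=p$, we find
$$
	\sqrt p\,|q|\le C\Rop(J_{p,q})+C_Jp^{3/2}.
$$
By Freedman and He \cite{FHe}, a satellite with winding number $p$ of a nontrivial knot has crossing number at least $p^2$. So \eqref{eq:buck} gives $p^{3/2}\le C\Rop(J_{p,q})$, and the lower bound follows.

\subsubsection{Upper bounds}
We describe braids by motions of points in the $(x_1,x_2)$-plane. Strands are numbered in the lexicographic order of $(x_1,x_2)$. The ordered configurations form a convex set, which serves as the base point of the braid group.

Call a smooth motion \emph{admissible} if the points stay in the half-plane $x_1\le-1$ at mutual distance at least one, have speed and acceleration at most one, and are at rest at both ends. The following lemma is proved in the Appendix.

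\begin{lemma}\label{lem:motion}
	Let $P,P'$ be two sets of $n$ points of $\Z^2\cap\{x_1\le-1\}$ within distance $R\ge\sqrt n$ of the origin, and let $b\in\Z$. There is an admissible motion from $P$ to $P'$ that represents $\delta_n^b$, stays within distance $CR$ of the origin, and lasts at most $CR(1+|b|/n)$.
\end{lemma}

The curves built below have curvature $O(1)$, and any two of their points at distance less than some $c$ are joined by an arc of comparable length. Such a curve has thickness bounded below \cite{LSDR,CKS02}, so we only need to estimate its length.

\medskip
\noindent\textit{Algebraic knots:}
Put $b_1=\beta_1$, and $b_k=\beta_k-\beta_{k-1}$ for $k\ge2$. Then $K$ is the closure of the $\beta_0$-braid
\begin{equation}\label{eq:braid}
	\delta_{e_0}^{b_1}\,\delta_{e_1}^{b_2}\cdots\delta_{e_{g-1}}^{b_g}.
\end{equation}
Indeed, by induction the first $k$ factors close up to $e_k$ parallel copies of $K^{(k)}$ on its cabling torus, that is, with framing $p_kq_k$, and the first $e_k$ strands form a cross-section of this family. The next factor turns it into the $(e_k,e_kp_kq_k+b_{k+1})$-cable of $K^{(k)}$. By \eqref{eq:cabling} this consists of $e_{k+1}$ parallel copies of $K^{(k+1)}$.

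Let the height $x_3$ play the role of time. At the start of stage $k$ there are $e_{k-1}$ active points, at lattice positions within distance $C\sqrt{e_{k-1}}$ of the origin. By Lemma~\ref{lem:motion} we perform $\delta_{e_{k-1}}^{b_k}$, ending in a position where the first $e_k$ points lie strictly to the left of the others. Those others are not needed again. At this height we lead them to their mirror images in the plane $x_1=0$, along concentric upward semicircles in the planes $x_2=\mathrm{const}$.

The first $e_k$ points wait until they are above these semicircles. They then move to their starting position for stage $k+1$, by Lemma~\ref{lem:motion} with $b=0$. After stage $g$ the one remaining strand is led across as well.

In the half-space $x_1\ge1$ we place the mirror image of the same construction with every $b_k$ replaced by $0$, keeping the durations and the end positions of the stages. We join the two halves at the bottom by downward semicircles. The resulting curve is the closure of \eqref{eq:braid}. Stage $k$ lasts $O\big(\sqrt{e_{k-1}}(1+b_k/e_{k-1})\big)$ and involves $2e_{k-1}$ strands. Including the semicircles, the total length is at most
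$$
	C\sum_{k=1}^g\big(e_{k-1}^{3/2}+b_k\sqrt{e_{k-1}}\big)\le C\sum_{k=1}^g\beta_k\sqrt{e_{k-1}}.
$$

\medskip
\noindent\textit{Cables:}
Fix a smooth representative of $J$ that crosses some horizontal slab in vertical segments. Fix also a Seifert-framed normal frame that is constant along these segments. Dilate by $C_J\sqrt p$ and stretch the slab to height $T=C_J\sqrt p\,(1+|q|/p)$. Stretching does not change the framing, and the new curve has length at most $C_JT$.

Transport $p$ lattice points, lying within distance $C\sqrt p$ of the origin, along this curve by means of the frame. On one vertical segment insert the motion for $\delta_p^q$ from Lemma~\ref{lem:motion}. This gives $J_{p,q}$ with length at most $C_JpT$, as required.\qed

\appendix
\section{}

\subsection{Proof of Lemma~\ref{lem:linear}}
Put $k=\Ord(K)$. By continuity we may assume that $t>0$ and $kt<2-t$.

Consider the knot Floer complex of $K$ over $\F_2[u,v]$. Its reduction modulo $u$ computes $HFK^-(K)$. It therefore has a homogeneous basis $a,b_1,\dots,b_m,c_1,\dots,c_m$ such that, modulo $u$,
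$$
	\partial a=\partial c_i=0,\qquad \partial b_i=v^{k_i}c_i,\qquad 0\le k_i\le k.
$$
The generator $a$ has Maslov grading $0$ and Alexander grading $\tau(K)$.

We recall the definition of $\Ups$ from \cite{OSS}. One substitutes $u=s^{2-t}$ and $v=s^t$, and works over the valuation ring $\mathcal R$ of long power series in $s$ with nonnegative real exponents. The complex is graded by the Maslov grading minus $t$ times the Alexander grading, with $s$ in degree $-1$. Then $\Ups_K(t)$ is the largest degree of a homogeneous non-torsion homology class. The degree of $a$ is $-t\tau(K)$.

Let $B$ be the block of $\partial$ from the span of the $b_i$ to the span of the $c_i$. Then $B=\operatorname{diag}(s^{tk_i})+s^{2-t}E$, where $E$ has entries in $\mathcal R$. As $kt<2-t$, the matrix $B$ is invertible over the fraction field of $\mathcal R$, and $s^{kt}B^{-1}$ has entries in $\mathcal R$. Indicating components by subscripts, define
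$$
	\iota=a+B^{-1}(\partial a)_c,\qquad \pi(a)=1,\quad\pi(b_i)=0,\quad\pi(c_i)=(\partial B^{-1}c_i)_a.
$$
Both $\partial a$ and the $a$-components of the $\partial b_i$ are divisible by $s^{2-t}$. So $\iota$ and $\pi$ are defined over $\mathcal R$. They are homogeneous, and $\pi(\iota)=1$.

Over the fraction field, the elements $x$ with $x_c=(\partial x)_c=0$ form a one-dimensional subcomplex spanned by $\iota$. Hence $\partial\iota=0$. The kernel of $\pi$ is the acyclic subcomplex with basis $b_i,\partial b_i$. Its quotient is one-dimensional, so $\pi\partial=0$.

It follows that a cycle $x$ over $\mathcal R$ represents a non-torsion class exactly when $\pi(x)\ne0$. Such a cycle, if homogeneous, has degree at most that of $a$, with equality for $x=\iota$. Thus $\Ups_K(t)=-t\tau(K)$.\qed

\subsection{Technical Lemmas}

\subsubsection*{Proof of Lemma~\ref{lem:sticks}}
(i) Remove from $\partial Q$ a small open square whose closure misses $L$. What remains is the image of a planar square under a homeomorphism that is linear on each triangle of a triangulation with $O(1)$ triangles. We may assume that the $m$ points have distinct abscissae in the square.

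In this order some two neighbors are an entry point and an exit point. Pair them, remove them and repeat. No two of the resulting pairs are interlaced. Join the points of each pair by a path that goes up, across and down. Put the horizontal parts above all $m$ points, with outer pairs above inner ones. These paths are disjoint, and the image of each has $O(1)$ sticks.

(ii) A segment between generic points of two different components misses the rest of the link, after a small perturbation of the link if needed. A thin band along it, with a half twist if the orientations require one, joins the two components and adds $O(1)$ sticks. There are at most $s$ components.\qed

\subsubsection*{Proof of Lemma~\ref{lem:motion}}
First let $b=0$. List the points of $P$ and $P'$ in lexicographic order as $(\xi_i,\eta_i)$ and $(\xi_i',\eta_i')$. Move them simultaneously along the segments
$$
	(\xi_i,\eta_i)\to(\xi_i+\xi_i',\eta_i)\to(\xi_i+\xi_i',\eta_i')\to(\xi_i',\eta_i').
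$$
For $i<j$ the difference of the first coordinates is nonnegative throughout. Whenever it is less than one, the difference of the second coordinates is at least one. So the order is preserved and the points stay at distance at least one. After a change of time the motion is admissible and lasts $O(R)$.

Next we realize a half twist, of either sign, on a block of consecutive strands. By the first step we can move to a lattice configuration of radius $O(R)$ in which the block lies in a disc centered at a lattice point. We take the disc inside $\{x_1\le-1\}$, with the earlier points at least one unit to its left and the later points at least one unit to its right. Rotating the disc by $\pm\pi$ takes time $O(R)$ and ends in a lattice configuration.

Finally, write $b=an+d$ with $0\le d<n$, and let $\Delta$ be the half twist on all $n$ strands. Then $\delta_n^n=\Delta^2$. The braid $\delta_n^d$ passes a block of $d$ strands over the other $n-d$ and gives it a full twist. Hence $\delta_n^d=\Delta\Delta'(\Delta'')^{-1}$, where $\Delta'$ and $\Delta''$ are the half twists on these two blocks. So $\delta_n^b$ is a product of $O(1+|b|/n)$ half twists on blocks. We perform them one after the other and then move to $P'$ by the first step.\qed

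\end{document}
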